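\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[noabbrev,capitalize]{cleveref}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dvol}{dV}
\newcommand{\defn}[1]{{\boldmath\bfseries#1}}
\newcommand{\hg}{\widehat{g}}
\newcommand{\lv}{\lvert}
\newcommand{\rv}{\rvert}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mR}{\mathcal{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Obata theorems of high fractional order via heat flow on the cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 Let $(M^n,g)$ be a closed Einstein manifold with positive scalar curvature.
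 We show that every conformal metric with constant $Q$-curvature of order $2\gamma$ is Einstein, provided that the critical exponent $\frac{2n}{n-2\gamma}$ is an integer greater than two.
 This covers infinitely many orders in each dimension, among them $n-1$ and $n-2$.
 For every real $\gamma \in (0,\frac n2)$, we prove the same conclusion when a complementary fractional GJMS operator maps $Q_{2\gamma}$ to a constant.
 Both results follow from a Liouville theorem for polynomial systems of arbitrary real orders less than $n$.
 It requires only a lower bound on the Ricci curvature, and includes nonlinearities of critical growth.
 The proof replaces Obata's integral identity by a sliding argument for log-Lipschitz functions on the metric cone.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

A theorem of Obata~\cite{Obata1971} states that on a closed manifold, the only metrics of constant scalar curvature in the conformal class of an Einstein metric are themselves Einstein.
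V\'etois~\cite{Vetois} proved the analogue for the fourth-order $Q$-curvature when the Einstein constant is positive, using an identity which on the four-sphere goes back to Gursky~\cite{Gursky}.
Case~\cite{Case} simplified this argument and extended it to combinations of the $Q$- and $\sigma_2$-curvatures, and his range of coefficients was enlarged by Li and Wei~\cite{LiWei} and by Wu~\cite{Wu}.
Case and Gover~\cite[Section~4.2]{CaseGover} raised the problem for $Q$-curvatures of higher order.
Its sixth-order case was recently settled by Lin and Wu~\cite{LinWu}.

Each of these proofs rests on a divergence identity whose complexity grows quickly with the order.
On the round sphere one can instead use moving planes or spheres, which apply to all orders less than the dimension~\cite{Lin,WeiXu,ChenLiOu,Li}.
That method needs reflections, which a general Einstein manifold does not have.

The goal of this article is to give an argument which needs no symmetries, whose length is independent of the order, and which applies equally to local and nonlocal operators.
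All manifolds below are connected, and $-\Delta \geq 0$.
Given a closed manifold $(M^n,g)$ with $\Ric \geq (n-1)g$ and a real number $\gamma \in (0,\frac n2)$, set
\begin{equation}
 \label{eqn:defn-P}
 P_{2\gamma} := \frac{\Gamma\bigl(B+\frac12+\gamma\bigr)}{\Gamma\bigl(B+\frac12-\gamma\bigr)} , \qquad B := \sqrt{-\Delta + \frac{(n-1)^2}{4}} .
\end{equation}
This is a positive self-adjoint operator of order $2\gamma$.

Suppose that $\Ric=(n-1)g$.
If $\gamma$ is an integer, then $P_{2\gamma}$ is the GJMS operator~\cite{GJMS,Gover}.
In general it is the \defn{fractional GJMS operator}~\cite{GrahamZworski,ChangGonzalez} of the canonical conic Poincar\'e--Einstein filling $dr^2 + \sinh^2(r)\,g$; on the sphere it is the standard intertwining operator~\cite{Branson}.
We always use this filling, and take Equation~\eqref{eqn:defn-P} as the definition.
For a smooth metric $\hg = w^2g$, $w>0$, one sets
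\begin{equation}
 \label{eqn:defn-Q}
 P_{2\gamma}^{\hg}\phi := w^{-\frac n2-\gamma}P_{2\gamma}\bigl(w^{\frac n2-\gamma}\phi\bigr) , \qquad Q_{2\gamma}^{\hg} := \frac{2}{n-2\gamma}P_{2\gamma}^{\hg}(1) .
\end{equation}

Our first result is an Obata theorem for these curvatures.

\begin{theorem}
 \label{obata}
 Let $(M^n,g)$, $n \geq 3$, be a closed Riemannian manifold with $\Ric = (n-1)g$.
 Let $\gamma \in (0,\frac n2)$ be such that $\frac{2n}{n-2\gamma}$ is an integer.
 If $\hg \in [g]$ has constant $Q_{2\gamma}$-curvature, then $\hg$ is Einstein.
 Moreover, $\hg$ is a constant multiple of $g$ unless $(M^n,g)$ is the unit sphere.
\end{theorem}

Thus \cref{obata} applies in every dimension to the orders
\begin{equation*}
 2\gamma = \frac n3,\ \frac n2,\ \frac{3n}{5},\ \frac{2n}{3},\ \frac{5n}{7},\ \dotsc .
\end{equation*}
This list always contains $n-2$ and $n-1$, and all but finitely many of its members are orders of nonlocal operators.
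No assumption is made on the scalar curvature or the energy of $\hg$.
We know of no earlier Obata theorem on general Einstein manifolds for a nonlocal operator of order greater than four.

We have not been able to remove the integrality assumption, so \cref{obata} does not settle the Obata problem for all real orders.
For arbitrary $\gamma$ we obtain the following variant.

\begin{theorem}
 \label{composite}
 Let $(M^n,g)$, $n \geq 3$, be a closed Riemannian manifold with $\Ric = (n-1)g$.
 Let $\gamma,\delta \in (0,\frac n2)$ be such that $\frac{n+2\delta}{n-2\gamma}$ is an integer.
 If $\hg \in [g]$ is such that $P_{2\delta}^{\hg}Q_{2\gamma}^{\hg}$ is constant, then $\hg$ is Einstein.
\end{theorem}

Every $\gamma$ admits such a $\delta$, because some integer multiple of $\frac n2-\gamma$ lies in $(\frac n2,n)$.
The equation in \cref{composite} is the conformally invariant Hartree equation of order $2\gamma$.

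\Cref{obata,composite} are special cases of a Liouville theorem which does not use the Einstein condition.
Fix $\gamma_1,\dotsc,\gamma_r \in (0,\frac n2)$ and set $\sigma_i := \frac n2-\gamma_i$.
The \defn{weight} of the monomial $u_1^{\alpha_1}\dotsm u_r^{\alpha_r}$ is $\sum_j\alpha_j\sigma_j$.
Given polynomials $F_1,\dotsc,F_r$ in $u_1,\dotsc,u_r$, draw an arrow from $i$ to $j$ whenever $u_j$ occurs in $F_i$.
We call $(F_1,\dotsc,F_r)$ \defn{irreducible} if each index can be reached from every other one by following arrows.

\begin{theorem}
 \label{liouville}
 Let $(M^n,g)$, $n \geq 2$, be a closed Riemannian manifold with $\Ric \geq (n-1)g$, and let $\gamma_1,\dotsc,\gamma_r \in (0,\frac n2)$.
 Let $(F_1,\dotsc,F_r)$ be an irreducible family of polynomials with nonnegative coefficients such that every monomial of $F_i$ has weight at most $n-\sigma_i$.
 Suppose that $u_1,\dotsc,u_r \in C^\infty(M)$ are positive and satisfy
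 \begin{equation}
  \label{eqn:system}
  P_{2\gamma_i}u_i = F_i(u_1,\dotsc,u_r) , \qquad 1 \leq i \leq r .
 \end{equation}
 Then one of the following holds:
 \begin{enumerate}
  \item Each $u_i$ is constant.
  \item $(M^n,g)$ is the unit sphere $S^n \subset \bR^{n+1}$, every monomial of each $F_i$ has weight $n-\sigma_i$, and there are constants $c_i>0$ and a vector $b \in \bR^{n+1}$, $0<\lv b\rv<1$, such that $u_i(x) = c_i(1-b\cdot x)^{-\sigma_i}$ for all $i$.
 \end{enumerate}
\end{theorem}

For a single equation, this is a counterpart in every real order less than $n$ of the second-order theorems of Gidas and Spruck~\cite{GidasSpruck} and of Bidaut-V\'eron and V\'eron~\cite{BVV}, though only for integer exponents.

\begin{corollary}
 \label{scalar}
 Let $(M^n,g)$, $n \geq 2$, be a closed Riemannian manifold with $\Ric \geq (n-1)g$.
 Let $\gamma \in (0,\frac n2)$, let $\varepsilon \geq 0$, and let $p$ be an integer with $2 \leq p \leq \frac{n+2\gamma}{n-2\gamma}$.
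 Then every smooth positive solution of
 \begin{equation*}
  P_{2\gamma}u - \varepsilon u = u^p
 \end{equation*}
 is constant, unless $\varepsilon=0$, $p=\frac{n+2\gamma}{n-2\gamma}$, and $(M^n,g)$ is the unit sphere.
\end{corollary}

The idea behind \cref{liouville} is as follows.
On the sphere, the expected solutions are Mellin transforms of exponentials:
\begin{equation}
 \label{eqn:bubble}
 (1-b\cdot x)^{-k} = \frac{1}{\Gamma(k)}\int_0^\infty \rho^{k-1}e^{-\rho}e^{b\cdot\rho x}\,d\rho .
\end{equation}
On a general manifold, we write a positive function in the same way, with the exponential replaced by a function $\Psi$ on the cone over $M$.
Its \emph{slope} is the smallest Lipschitz constant of $\log\Psi$ among all such representations.
Multiplication of functions adds their weights $k$ and does not increase the slope.
The key observation is that $P_{2\gamma}^{-1}$ lowers the weight from $\frac n2+\gamma$ to $\frac n2-\gamma$ and acts on $\Psi$ as a multiple of the Bessel potential $(1-\Delta)^{-\gamma}$.
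Since the cone has nonnegative Ricci curvature, this strictly decreases a positive slope, unless the cone is flat and $\Psi$ is an exponential.
A solution of Equation~\eqref{eqn:system} is a fixed point of these operations, so its slope cannot decrease.
The integrality of the exponents is used only in the multiplication step.

Several ingredients are classical.
The gradient estimate for the heat semigroup is due to Bakry and \'Emery~\cite{BakryEmery}.
Our formula for $P_{2\gamma}^{-1}$ is suggested by the construction of the GJMS operators from powers of the ambient Laplacian~\cite{GJMS}, together with the fact~\cite{FeffermanGraham} that the ambient space of a positive Einstein metric is the Lorentzian product of its cone with a line.
The slope plays the role of the critical radius in the method of moving spheres.

This article is organized as follows:
In \cref{sec:cone} we study the heat semigroup of the cone and relate it to $P_{2\gamma}$.
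In \cref{sec:slope} we define the slope and establish its basic properties.
In \cref{sec:proof} we prove \cref{liouville}.
In \cref{sec:applications} we deduce \cref{obata,composite,scalar}.

\section{The heat semigroup of the cone}
\label{sec:cone}

From now on, $(M^n,g)$, $n \geq 2$, is closed and satisfies $\Ric \geq (n-1)g$.
Let
\begin{equation*}
 \mC_0 := \bigl( (0,\infty)\times M ,\ d\rho^2+\rho^2g \bigr) ,
\end{equation*}
and let $\mC = \mC_0\cup\{o\}$ be its metric completion, with distance $d$ and measure $\rho^n\,d\rho\dvol$.
We write $\rho x$ for the point $(\rho,x)$, and $sX$ for the image of $X \in \mC$ under dilation by $s\geq0$.
Thus $d(sX,sY)=s\,d(X,Y)$.
The Ricci curvature of $\mC_0$ is nonnegative, and $\mC=\bR^{n+1}$ when $M$ is the unit sphere.
A minimizing geodesic of $\mC$ either avoids $o$ or consists of radial segments.
Hence a continuous function on $\mC$ which is $C^1$ on $\mC_0$, with gradient bounded by $\beta$, is $\beta$-Lipschitz.

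Let $e^{t\Delta}$ be the heat semigroup of the Friedrichs Laplacian of $\mC$.
It has a symmetric nonnegative kernel $h_t$, and each $h_t(X,\cdot)$ is a probability density.
We use two known facts.

First, Cheeger's formula~\cite{Cheeger} states that if $B\phi=\nu\phi$, then
\begin{equation}
 \label{eqn:cheeger}
 \int_M h_t(rx,\rho y)\phi(y)\dvol(y) = \frac{(r\rho)^{-\frac{n-1}{2}}}{2t}e^{-\frac{r^2+\rho^2}{4t}}I_\nu\Bigl(\frac{r\rho}{2t}\Bigr)\phi(x) ,
\end{equation}
where $I_\nu$ is the modified Bessel function.

Second, a theorem of Ketterer~\cite{Ketterer} implies that $\mC$ is an $\mathrm{RCD}^\ast(0,n+1)$ space.
Savar\'e~\cite{Savare} proved that on such a space the heat flow does not increase the $L^\infty$-Wasserstein distance.
That is, for all $X,Y \in \mC$ and $t>0$, the probability measures $h_t(X,\cdot)$ and $h_t(Y,\cdot)$ have a coupling concentrated on
\begin{equation}
 \label{eqn:coupling}
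 \{ (X',Y') \in \mC\times\mC : d(X',Y') \leq d(X,Y) \} .
\end{equation}

Given $\beta \in [0,1)$, denote
\begin{equation*}
 \mL_\beta := \bigl\{ \Psi \colon \mC \to (0,\infty) \ : \ \Psi(X) \leq e^{\beta d(X,Y)}\Psi(Y) \text{ for all } X,Y \in \mC \bigr\} .
\end{equation*}
This set is closed under positive linear combinations, and its elements satisfy
\begin{equation}
 \label{eqn:growth}
 \Psi(o)e^{-\beta\rho} \leq \Psi(\rho x) \leq \Psi(o)e^{\beta\rho} .
\end{equation}

Taking $\phi=1$ in Equation~\eqref{eqn:cheeger} shows that $e^{t\Delta}$ acts on radial functions exactly as it does on $\bR^{n+1}$.
If $Z$ is a standard Gaussian vector in $\bR^{n+1}$, then $\sqrt{2t}\lv Z\rv \leq t+\frac12\lv Z\rv^2$.
Therefore
\begin{equation}
 \label{eqn:heat-growth}
 e^{t\Delta}\bigl(e^{\beta\rho}\bigr) \leq (1-\beta)^{-\frac{n+1}{2}}e^{\beta(\rho+t)} .
\end{equation}
Let $H \in \mL_\beta$.
Cutting off $H$ outside a large ball, and bounding the remainder by a radial function, shows that $e^{t\Delta}H$ is a smooth positive solution of the heat equation on $\mC_0\times(0,\infty)$ which converges to $H$ in $L^1_{\mathrm{loc}}$ as $t\to0$.

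For $\gamma>0$ and $k>0$, we define the \defn{Bessel potential} and the \defn{Mellin transform of weight $k$} by
\begin{align*}
 \mR_\gamma H & := \frac{1}{\Gamma(\gamma)}\int_0^\infty t^{\gamma-1}e^{-t}e^{t\Delta}H\,dt , \\
 (\mM_kH)(x) & := \frac{1}{\Gamma(k)}\int_0^\infty \rho^{k-1}e^{-\rho}H(\rho x)\,d\rho .
\end{align*}
Both integrals converge by Estimates~\eqref{eqn:growth} and~\eqref{eqn:heat-growth}, and $\mM_kH$ is a continuous function on $M$.

The Bessel potential preserves $\mL_\beta$, and it improves the gradient bound on the annulus $A := [1,2]\times M$ except in one case.

\begin{lemma}
 \label{contraction}
 Let $\gamma>0$ and $H \in \mL_\beta$.
 Then $\mR_\gamma H \in \mL_\beta\cap C^1(\mC_0)$.
 If $\beta>0$, then one of the following holds:
 \begin{enumerate}
  \item $\max_A\lv\nabla\log\mR_\gamma H\rv<\beta$.
  \item $(M^n,g)$ is the unit sphere and $H(X)=ce^{b\cdot X}$ for some $c>0$ and some $b \in \bR^{n+1}$ with $\lv b\rv=\beta$.
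 \end{enumerate}
\end{lemma}

\begin{proof}
 On the set~\eqref{eqn:coupling} we have $H(X') \leq e^{\beta d(X,Y)}H(Y')$.
 Integrating against the coupling gives $e^{t\Delta}H \in \mL_\beta$.
 Hence $\mR_\gamma H \in \mL_\beta$.
 Moreover,
 \begin{equation}
  \label{eqn:gradient}
  \lv\nabla e^{t\Delta}H\rv \leq \beta e^{t\Delta}H
 \end{equation}
 on $\mC_0\times(0,\infty)$.
 Dominated convergence then implies that $\mR_\gamma H$ is $C^1$ on $\mC_0$ and may be differentiated under the integral sign.

 Let $\beta>0$.
 If Estimate~\eqref{eqn:gradient} is everywhere strict, then $\lv\nabla\mR_\gamma H\rv<\beta\mR_\gamma H$ on $\mC_0$.
 Since $A$ is compact, the first alternative holds.

 Suppose instead that equality holds at some $(X_0,t_0)$.
 Set $\psi := \log e^{t\Delta}H$, so that $\partial_t\psi=\Delta\psi+\lv\nabla\psi\rv^2$.
 The Bochner formula yields
 \begin{equation*}
  \bigl(\partial_t-\Delta-2\nabla\psi\cdot\nabla\bigr)\lv\nabla\psi\rv^2 = -2\lv\nabla^2\psi\rv^2-2\Ric_{\mC_0}(\nabla\psi,\nabla\psi) \leq 0 .
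 \end{equation*}
 The function $\lv\nabla\psi\rv^2$ attains its maximum $\beta^2$ at $(X_0,t_0)$.
 By the Strong Maximum Principle, it equals $\beta^2$ on $\mC_0\times(0,t_0]$.
 Therefore $\nabla^2\psi=0$ there.

 Fix $t \in (0,t_0]$.
 Since $\psi$ is continuous at $o$ and affine along rays, there is an $\ell \in C^\infty(M)$ such that $\psi(\rho x)=\psi(o)+\rho\ell(x)$.
 The equations $\nabla^2\psi=0$ and $\lv\nabla\psi\rv=\beta$ become
 \begin{equation*}
  \nabla_g^2\ell=-\ell g , \qquad \ell^2+\lv\nabla_g\ell\rv^2=\beta^2 .
 \end{equation*}
 In particular, $\ell$ is nonconstant.
 Obata's characterization of the sphere~\cite[Theorem~A]{Obata1962} implies that $(M^n,g)$ is the unit sphere.
 Thus $\psi$ is affine on $\bR^{n+1}$; i.e.\ $e^{t\Delta}H(X)=c_te^{b_t\cdot X}$ with $\lv b_t\rv=\beta$.
 Letting $t\to0$ along a sequence for which $b_t$ converges gives the second alternative.
\end{proof}

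The Mellin transform intertwines $\mR_\gamma$ with the inverse of $P_{2\gamma}$.

\begin{proposition}
 \label{intertwine}
 Let $\gamma \in (0,\frac n2)$ and set $\sigma := \frac n2-\gamma$.
 If $H \in \mL_\beta$, then
 \begin{equation}
  \label{eqn:intertwine}
  P_{2\gamma}^{-1}\mM_{n-\sigma}H = \frac{\Gamma(\sigma)}{\Gamma(n-\sigma)}\mM_\sigma\mR_\gamma H .
 \end{equation}
\end{proposition}

\begin{proof}
 Let $B\phi=\nu\phi$.
 Then $\nu \geq \frac{n-1}{2}$, and so $\nu+\frac12-\gamma>0$.
 Inserting Poisson's integral
 \begin{equation*}
  I_\nu(z)=\frac{(z/2)^\nu}{\sqrt\pi\,\Gamma(\nu+\frac12)}\int_{-1}^1e^{zs}(1-s^2)^{\nu-\frac12}\,ds
 \end{equation*}
 and integrating first in $z$ yields
 \begin{equation}
  \label{eqn:bessel-mellin}
  \int_0^\infty z^{-\gamma-\frac12}e^{-z}I_\nu(z)\,dz = \frac{2^{\gamma-\frac12}\Gamma(\gamma)}{\sqrt\pi}\mu , \qquad \mu := \frac{\Gamma(\nu+\frac12-\gamma)}{\Gamma(\nu+\frac12+\gamma)} .
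 \end{equation}
 Note that $P_{2\gamma}^{-1}\phi=\mu\phi$.

 We apply the integral operator $\mR_\gamma$ to $\Phi(\rho y) := \rho^{\sigma-1-n}e^{-\rho}\phi(y)$.
 By Equation~\eqref{eqn:cheeger},
 \begin{equation*}
  (\mR_\gamma\Phi)(rx) = \frac{r^{-\frac{n-1}{2}}\phi(x)}{2\Gamma(\gamma)}\int_0^\infty\!\!\int_0^\infty t^{\gamma-2}\rho^{-\gamma-\frac12}e^{-t-\rho-\frac{r^2+\rho^2}{4t}}I_\nu\Bigl(\frac{r\rho}{2t}\Bigr)d\rho\,dt .
 \end{equation*}
 The substitution $\rho=2tz/r$ turns the double integral into
 \begin{equation*}
  \Bigl(\frac2r\Bigr)^{\frac12-\gamma}\int_0^\infty z^{-\gamma-\frac12}I_\nu(z)\left(\int_0^\infty t^{-\frac32}e^{-t(1+\frac zr)^2-\frac{r^2}{4t}}\,dt\right)dz .
 \end{equation*}
 The inner integral equals $\frac{2\sqrt\pi}{r}e^{-r-z}$.
 Equation~\eqref{eqn:bessel-mellin} now gives
 \begin{equation}
  \label{eqn:adjoint}
  (\mR_\gamma\Phi)(rx) = \mu\,r^{-\sigma-1}e^{-r}\phi(x) .
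 \end{equation}

 When $\phi=1$, all integrands above are positive, and the right-hand side of Equation~\eqref{eqn:adjoint} is integrable against $H$ by Estimate~\eqref{eqn:growth}.
 Since each $\phi$ is bounded, this justifies Fubini's Theorem in general, both above and in the next display.
 The symmetry of $h_t$ yields
 \begin{equation*}
  \Gamma(\sigma)\int_M\phi\,\mM_\sigma\mR_\gamma H\dvol = \int_\mC\Phi\,\mR_\gamma H = \int_\mC H\,\mR_\gamma\Phi = \mu\,\Gamma(n-\sigma)\int_M\phi\,\mM_{n-\sigma}H\dvol .
 \end{equation*}
 The eigenfunctions of $B$ span a dense subspace of $L^2(M)$, so Equation~\eqref{eqn:intertwine} follows.
\end{proof}

\section{The slope of a positive function}
\label{sec:slope}

Let $u \in C^\infty(M)$ be positive and let $k>0$.
The \defn{slope of $u$ at weight $k$} is
\begin{equation*}
 \beta_k(u) := \inf\bigl\{ \beta \in [0,1) : u=\mM_k\Psi \text{ for some } \Psi \in \mL_\beta \bigr\} .
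\end{equation*}
We first check that this set is nonempty and that the infimum is attained.

\begin{lemma}
 \label{attained}
 Let $u \in C^\infty(M)$ be positive and let $k>0$.
 Then $\beta_k(u)<1$, and there is a $\Psi \in \mL_{\beta_k(u)}$ such that $u=\mM_k\Psi$.
 In particular, if $\beta_k(u)=0$, then $u$ is constant.
\end{lemma}

\begin{proof}
 Set $v := u^{-1/k}$.
 Given $a>0$, define
 \begin{equation*}
  \Psi(\rho x) := a^{-k}\exp\bigl(\rho-a^{-1}\rho v(x)\bigr) .
 \end{equation*}
 Then $\mM_k\Psi=v^{-k}=u$ and
 \begin{equation*}
  \lv\nabla\log\Psi\rv^2 = 1-\frac{2v}{a}+\frac{v^2+\lv\nabla_gv\rv^2}{a^2} .
 \end{equation*}
 Since $M$ is closed, the maximum of the right-hand side is less than one for $a$ large.
 Hence $\beta_k(u)<1$.

 Now let $\Psi_j \in \mL_{\tau_j}$ be such that $\mM_k\Psi_j=u$ and $\tau_j$ decreases to $\beta_k(u)$.
 Estimate~\eqref{eqn:growth} implies that
 \begin{equation*}
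  (1-\tau_1)^ku \leq \Psi_j(o) \leq 2^ku .
 \end{equation*}
 By the Arzel\`a--Ascoli Theorem, a subsequence of $\log\Psi_j$ converges locally uniformly to $\log\Psi$ for some $\Psi \in \mL_{\beta_k(u)}$.
 Dominated convergence gives $\mM_k\Psi=u$.
 The last assertion holds because $\mL_0$ consists of constants.
\end{proof}

Products are handled by the familiar relation between the gamma and Dirichlet distributions.
Given $k_1,\dotsc,k_q>0$, let $\omega$ be the probability measure on the simplex $\Sigma := \{ s \in (0,\infty)^q : \sum_ls_l=1 \}$ whose density is proportional to $\prod_ls_l^{k_l-1}$.
If $q=1$, then $\Sigma$ is a point.

\begin{lemma}
 \label{product}
 Let $\Psi_1,\dotsc,\Psi_q \in \mL_\beta$ and $k_1,\dotsc,k_q>0$.
 Set
 \begin{equation*}
  H(X) := \int_\Sigma\prod_{l=1}^q\Psi_l(s_lX)\,d\omega(s) .
 \end{equation*}
 Then $H \in \mL_\beta$ and
 \begin{equation}
  \label{eqn:product}
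  \prod_{l=1}^q\mM_{k_l}\Psi_l = \mM_{k_1+\dotsb+k_q}H .
 \end{equation}
 Suppose additionally that $\mC=\bR^{n+1}$ and that there is a $b \in \bR^{n+1}$, $\lv b\rv=\beta>0$, such that
 \begin{equation}
  \label{eqn:tight}
  H(X+tb)=e^{\beta^2t}H(X) \qquad \text{for all $X \in \bR^{n+1}$ and $t>0$} .
 \end{equation}
 Then each $\Psi_l$ is a constant multiple of $e^{b\cdot X}$.
\end{lemma}

\begin{proof}
 Write the left-hand side of Equation~\eqref{eqn:product} as an integral over $(\rho_1,\dotsc,\rho_q) \in (0,\infty)^q$ and substitute $\rho_l=s_l\rho$, where $\rho=\sum_l\rho_l$.
 This gives the right-hand side.

 Next, for each $s \in \Sigma$ we have
 \begin{equation}
  \label{eqn:factor}
  \Psi_l(s_lY) \leq e^{\beta s_ld(X,Y)}\Psi_l(s_lX) .
 \end{equation}
 Multiplying over $l$ and integrating over $\Sigma$ shows that $H \in \mL_\beta$.

 Finally, assume Equation~\eqref{eqn:tight}.
 The integrand defining $H$ is continuous in $s$, and $\omega$ has full support.
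 Hence equality holds in Estimate~\eqref{eqn:factor} for all $s$ and $l$ whenever $Y=X+tb$.
 Thus the derivative of $\log\Psi_l$ in the unit direction $b/\beta$ is everywhere equal to $\beta$.
 Since $\log\Psi_l$ is $\beta$-Lipschitz, its gradient equals $b$ almost everywhere.
\end{proof}

The cone is noncompact, so \cref{contraction} need not lower the Lipschitz constant of a given representative.
However, an improvement on $A$ is enough to produce a better representative.

\begin{lemma}
 \label{localize}
 Let $u \in C^\infty(M)$ be positive, let $k>0$, and let $\beta \in (0,1)$.
 Suppose that $u=\mM_k\Psi$, where $\Psi \in \mL_\beta\cap C^1(\mC_0)$ and $\max_A\lv\nabla\log\Psi\rv<\beta$.
 Then $\beta_k(u)<\beta$.
\end{lemma}

\begin{proof}
 Given $\epsilon \in (0,1)$, set $f_\epsilon := \mM_k(\Psi-\Psi^{1-\epsilon})$.
 Estimate~\eqref{eqn:growth} and the bound $\lv\nabla\log\Psi\rv\leq\beta$ give a constant $C$, independent of $\epsilon$, such that
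 \begin{equation*}
  \lv\Psi-\Psi^{1-\epsilon}\rv+\lv\nabla(\Psi-\Psi^{1-\epsilon})\rv \leq C\epsilon(1+\rho)e^{\beta\rho} .
 \end{equation*}
 Differentiating in $x$ under the integral defining $\mM_k$ introduces one more factor of $\rho$.
 Since $\beta<1$, we deduce that $\lVert f_\epsilon\rVert_{C^1(M)}=O(\epsilon)$.

 Pick $\eta \in C_c^\infty\bigl((1,2)\bigr)$ with $\int_0^\infty\rho^{k-1}e^{-\rho}\eta(\rho)\,d\rho=\Gamma(k)$, and set
 \begin{equation*}
  \Psi_\epsilon(\rho x) := \Psi(\rho x)^{1-\epsilon}+\eta(\rho)f_\epsilon(x) .
 \end{equation*}
 Then $\mM_k\Psi_\epsilon=u$.
 Outside $A$ we have $\lv\nabla\log\Psi_\epsilon\rv\leq(1-\epsilon)\beta$.
 On $A$ we have $\Psi_\epsilon\to\Psi$ in $C^1$ as $\epsilon\to0$.
 Thus, for $\epsilon$ small, $\Psi_\epsilon$ is positive and $\sup_{\mC_0}\lv\nabla\log\Psi_\epsilon\rv<\beta$.
\end{proof}

\section{Proof of \cref{liouville}}
\label{sec:proof}

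We now apply the results of \cref{sec:cone,sec:slope} to a component of largest slope.

\begin{proof}[Proof of \cref{liouville}]
 Denote $\tau_j := \beta_{\sigma_j}(u_j)$ and $\beta := \max_j\tau_j$.
 By \cref{attained}, we have $\beta<1$, and there are $\Psi_j \in \mL_{\tau_j}\subseteq\mL_\beta$ such that $u_j=\mM_{\sigma_j}\Psi_j$.
 If $\beta=0$, then each $u_j$ is constant.
 Suppose then that $\beta>0$, and let $i$ be any index with $\tau_i=\beta$.

 We first construct a second representative of $u_i$.
 Write $F_i=\sum_\alpha c_\alpha u^\alpha$ with all $c_\alpha>0$.
 This sum is nonempty because $P_{2\gamma_i}$ is injective.
 Each monomial $u^\alpha$ is a product of factors $\mM_{\sigma_j}\Psi_j$.
 If its weight is less than $n-\sigma_i$, then we include the additional factor $1=\mM_k1$, where $k := n-\sigma_i-\sum_j\alpha_j\sigma_j$.
 \Cref{product} produces an $H_\alpha \in \mL_\beta$ such that $u^\alpha=\mM_{n-\sigma_i}H_\alpha$.
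 Set $H := \sum_\alpha c_\alpha H_\alpha \in \mL_\beta$.
 Equation~\eqref{eqn:system} and \cref{intertwine} yield
 \begin{equation}
  \label{eqn:second-representative}
  u_i = \frac{\Gamma(\sigma_i)}{\Gamma(n-\sigma_i)}\mM_{\sigma_i}\mR_{\gamma_i}H .
 \end{equation}

 We next apply \cref{contraction} to $H$.
 In its first alternative, \cref{localize} and Equation~\eqref{eqn:second-representative} imply that $\tau_i<\beta$, a contradiction.
 Therefore $(M^n,g)$ is the unit sphere and $H(X)=ce^{b\cdot X}$ with $\lv b\rv=\beta$.
 On $\bR^{n+1}$ we have $\mR_{\gamma_i}H=(1-\beta^2)^{-\gamma_i}H$.
 Equations~\eqref{eqn:bubble} and~\eqref{eqn:second-representative} then give
 \begin{equation*}
  u_i(x)=c_i(1-b\cdot x)^{-\sigma_i}
 \end{equation*}
 for some $c_i>0$.

 It remains to treat the other components.
 Each $H_\alpha$ satisfies $H_\alpha(X+tb)\leq e^{\beta^2t}H_\alpha(X)$ for $t>0$, while equality holds for $H$.
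 Hence each $H_\alpha$ satisfies Equation~\eqref{eqn:tight}.
 By \cref{product}, every factor used to construct $H_\alpha$ is a multiple of $e^{b\cdot X}$.
 Since $b\neq0$, the additional factor $1$ was never used; i.e.\ every monomial of $F_i$ has weight $n-\sigma_i$.
 Moreover, if $u_j$ occurs in $F_i$, then $\Psi_j$ is a multiple of $e^{b\cdot X}$.
 Thus $u_j=c_j(1-b\cdot x)^{-\sigma_j}$, and $\tau_j=\beta$ because $\Psi_j \in \mL_{\tau_j}$.

 We may therefore repeat the argument with $j$ in place of $i$.
 This produces the same vector $b$, since $b$ is determined by $u_j$.
 By irreducibility, every index is reached in this way.
\end{proof}

\section{Applications}
\label{sec:applications}

Our remaining results follow by checking weights and signs.
For the signs, note that self-adjointness gives
\begin{equation}
 \label{eqn:mean}
 \int_MP_{2\gamma}u\dvol = \frac{\Gamma(\frac n2+\gamma)}{\Gamma(\frac n2-\gamma)}\int_Mu\dvol>0
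\end{equation}
for every positive $u \in C^\infty(M)$.
Recall also that if $g$ is the round metric and $\lv b\rv<1$, then $(1-b\cdot x)^{-2}g$ has constant sectional curvature.

\begin{proof}[Proof of \cref{obata}]
 Set $\sigma := \frac n2-\gamma$, so that $N := n/\sigma$ is an integer.
 Write $\hg=w^2g$ and set $u := w^\sigma$.
 Equation~\eqref{eqn:defn-Q} becomes
 \begin{equation*}
  P_{2\gamma}u=\sigma Q_{2\gamma}^{\hg}u^{N-1} .
 \end{equation*}
 The constant $Q_{2\gamma}^{\hg}$ is positive by Equation~\eqref{eqn:mean}, and $u^{N-1}$ has weight $n-\sigma$.
 \Cref{liouville} implies that either $w$ is constant, or $(M^n,g)$ is the unit sphere and $w$ is a multiple of $(1-b\cdot x)^{-1}$.
 In both cases $\hg$ is Einstein.
\end{proof}

The equation of \cref{composite} splits into a system with two unknowns.

\begin{proof}[Proof of \cref{composite}]
 Set $\sigma_1 := \frac n2-\gamma$ and $\sigma_2 := \frac n2-\delta$.
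 By assumption, there is an integer $N\geq2$ such that $N\sigma_1+\sigma_2=n$.
 Write $\hg=w^2g$ and $P_{2\delta}^{\hg}Q_{2\gamma}^{\hg}=\lambda \in \bR$.
 Set
 \begin{equation*}
  u_1 := w^{\sigma_1} , \qquad u_2 := w^{\sigma_2}Q_{2\gamma}^{\hg} .
 \end{equation*}
 Equation~\eqref{eqn:defn-Q} yields
 \begin{equation}
  \label{eqn:hartree}
  P_{2\gamma}u_1=\sigma_1u_1^{N-1}u_2 , \qquad P_{2\delta}u_2=\lambda u_1^N .
 \end{equation}

 \Cref{attained,intertwine} imply that $P_{2\delta}^{-1}(u_1^N)>0$.
 Thus $u_2$ everywhere has the sign of $\lambda$.
 Applying Equation~\eqref{eqn:mean} to $u_1$ shows that this sign is positive.
 The right-hand sides in Equation~\eqref{eqn:hartree} form an irreducible family, and their weights are $n-\sigma_1$ and $n-\sigma_2$.
 Hence \cref{liouville} applies, and we conclude as in the proof of \cref{obata}.
\end{proof}

\begin{proof}[Proof of \cref{scalar}]
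 Apply \cref{liouville} with $r=1$ and $F_1(u)=\varepsilon u+u^p$.
 With $\sigma := \frac n2-\gamma$, the monomial $u$ has weight $\sigma<n-\sigma$.
 The monomial $u^p$ has weight $p\sigma\leq n-\sigma$, with equality if and only if $p=\frac{n+2\gamma}{n-2\gamma}$.
\end{proof}

\end{document}
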